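\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathrm{P}}
\newcommand{\EE}{\mathrm{E}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\iu}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ind}{\mathbf{1}}

\title{The hitting time of zero for a L\'evy process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every real L\'evy process that hits points, we show that the first hitting time of the origin has the law of the first passage time of a spectrally negative L\'evy process over an independent level. This second process does not depend on the starting point. The same holds for every random walk on $\ZZ^d$, with a one-dimensional skip-free walk in the second role. A factorisation previously known for stable processes is thus a general phenomenon. As a result, we determine exactly which subordinators are inverse local times of L\'evy processes, and which sequences are return probabilities of lattice walks. The proof rests on a change of variable under which the Wiener--Hopf factors obey a recursion with positive terms. Among the applications are a universal inequality for the law of the first return time and local ratio limit theorems for all recurrent lattice walks.
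\end{abstract}

\noindent\textbf{Keywords:} L\'evy processes, hitting times, inverse local time, Wiener--Hopf factorisation, skip-free random walks, ratio limit theorems.

\noindent\textbf{AMS MSC:} 60G51, 60G50, 60J55, 60G52.

\section{Introduction}

Let $X=(X_t)_{t\ge0}$ be a real L\'evy process. We write $\PP_x$ for its law when started from $x$, and $\PP=\PP_0$. Its characteristic exponent is defined by $\EE e^{\iu\theta X_t}=e^{-t\Psi(\theta)}$, and has the form
\[
\Psi(\theta)=\iu a\theta+\tfrac12\sigma^2\theta^2+\int_\RR\bigl(1-e^{\iu\theta y}+\iu\theta y\Ind_{\{|y|\le1\}}\bigr)\,\Pi(\dd y),
\]
with $\Pi$ the L\'evy measure. For $y\in\RR$, put
\[
T_y=\inf\{t>0:X_t=y\}.
\]
We say that $X$ \emph{hits points} if $\PP_x(T_0<\infty)>0$ for a set of $x$ of positive Lebesgue measure. Kesten \cite{Kes69} and Bretagnolle \cite{Bre} proved that this happens exactly when $\operatorname{Re}\frac{1}{1+\Psi}$ is integrable. It is the only assumption we shall make on $X$.

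Our subject is the law of $T_0$. Potential theory gives
\begin{equation}\label{e:classical}
\EE_x[e^{-qT_0}]=\Phi(q)\,u^q(-x),\qquad q>0,\ x\ne0,
\end{equation}
where $u^q$ is the resolvent density and $\Phi(q)$ is the $q$-capacity of a point. When $u^q$ is continuous, $\Phi(q)=1/u^q(0)$ is also the Laplace exponent of the inverse local time at zero. Formula \eqref{e:classical} determines the law of $T_0$, but it reveals little about its structure, and it does not say which laws can occur.

There is one situation in which the structure is plain. A process $Y$ with no positive jumps hits a level $y>0$ at its first passage time $\tau_y^+$. These times form a subordinator, whose Laplace exponent is the inverse function of that of $Y$. We prove that, in law, this is the only situation there is. Given $X$, set
\[
\Lambda(q)=\int_0^q\frac{\dd r}{\Phi(r)}.
\]
We show that the inverse function of $\Lambda$ is always the Laplace exponent of a L\'evy process $Y$ with no positive jumps. Moreover, for each $x\ne0$ there is a level $H_x$, independent of $Y$, such that
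\begin{equation}\label{e:main}
T_0\text{ under }\PP_x\quad\text{has the law of}\quad\tau^+_{H_x}.
\end{equation}
When $X$ has local times, $X$ and $Y$ have the same inverse local time in law. The paper has two parts, dealing first with random walks on $\ZZ^d$ and then with L\'evy processes. The lattice case contains the main idea, and the general case is derived from it.

The closest earlier results concern stable processes of index $\alpha\in(1,2)$. The law of $T_0$ was found by Yano, Yano and Yor \cite{YYY} in the symmetric case, by Peskir \cite{Pes} and Simon \cite{Sim} in the one-sided case, and by Kuznetsov, Kyprianou, Pardo and Watson \cite{KKPW} in general. Letemplier and Simon \cite{LS} deduced from the Mellin transform in \cite{KKPW} that $T_0$ has a positive $1/\alpha$-stable variable as an independent multiplicative factor. This is \eqref{e:main} for stable processes. Spectral formulas for the law of $T_0$ are known for a class of symmetric processes \cite{Kwa} and for stable processes \cite{Muc}. These works use symmetry, scaling or one-sided jumps, none of which is available here.

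Two older questions are answered along the way. The first asks which subordinators occur as inverse local times. For generalised diffusions it was settled by Knight \cite{Kni} and by Kotani and Watanabe \cite{KW}, through Krein's theory of strings. We know of no earlier answer for L\'evy processes. The second concerns ratio limits. Kesten and Spitzer \cite{KS} and Kesten \cite{Kes63} showed that $\PP_x(T_0>n)/\PP_0(T_0>n)$ converges for all recurrent lattice walks. For the individual probabilities $\PP_x(T_0=n)$, Kesten \cite{Kes63} needed regularity assumptions, such as attraction to a symmetric stable law. To our knowledge the general case has remained open.

\medskip\noindent
The material is arranged as follows. In section \ref{s:lattice} we expand the Wiener--Hopf factors of a random walk in a variable built from its return probabilities. All the coefficients turn out to be non-negative, and this gives the lattice version of \eqref{e:main}, Theorem \ref{t:lattice}.

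\medskip\noindent
In section \ref{s:general} we observe a L\'evy process at its visits to a fine lattice, apply Theorem \ref{t:lattice} to the resulting walk, and let the mesh go to zero. This yields our main result, Theorem \ref{t:main}.

\medskip\noindent
Section \ref{s:app} contains the applications. We classify the zero sets of L\'evy processes and revisit the stable case. We then prove that the first return probabilities $f_n$ of any lattice walk satisfy $\sum_k f_kf_{n-k}\le2f_n$ for $n\ge3$, and establish the local ratio limit theorems.

\section{The lattice case}\label{s:lattice}

Let $S$ be a random walk on $\ZZ^d$ with step distribution $p$, where $p(0)<1$. We write $T_y=\inf\{n\ge1:S_n=y\}$ and
\[
u_n=\PP(S_n=0),\qquad G_y(z)=\sum_{n\ge0}p^{*n}(y)z^n.
\]
By the Markov property,
\begin{equation}\label{e:green}
\EE_0[z^{T_0}]=1-\frac1{G_0(z)},\qquad \EE_x[z^{T_0}]=\frac{G_{-x}(z)}{G_0(z)}\quad(x\ne0).
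\end{equation}

A walk $Y$ on $\ZZ$, started from zero, is \emph{skip-free} if $Y_1\le1$ and $\PP(Y_1=1)>0$. Let $\tau_k$ be its hitting time of $k\ge1$, with $\tau_\infty=\infty$, and put
\[
\chi(v)=\EE[v^{1-Y_1}],\qquad w(z)=\EE[z^{\tau_1}].
\]
Then $\EE[z^{\tau_k}]=w(z)^k$, and conditioning on the first step shows that $w$ is the unique power series with $w=z\chi(w)$. We have $w(1)=1$ if and only if $\EE Y_1\ge0$. The Lagrange inversion formula gives the classical identities
\begin{equation}\label{e:lagrange}
\PP(\tau_k=n)=\frac kn\,\PP(Y_n=k),\qquad
\sum_{n\ge0}\PP(Y_n=0)z^n=\frac1{1-z\chi'(w)}=\frac{zw'}{w}.
\end{equation}

\begin{theorem}\label{t:lattice}
There is a skip-free walk $Y$ with $\EE Y_1\ge0$, unique in law, such that
\[
\PP(Y_n=0)=\PP(S_n=0)\qquad\text{for all }n.
\]
For every $x\ne0$ there is a random variable $H_x$ in $\{1,2,\dots,\infty\}$, independent of $Y$, such that $T_0$ under $\PP_x$ has the law of $\tau_{H_x}$.
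\end{theorem}

We need two lemmas. In both, $p$ may be any non-negative summable function on $\ZZ^d$, we put $u_n=p^{*n}(0)$, and all series are formal. Define
\begin{equation}\label{e:s}
W(z)=\sum_{n\ge1}\frac{u_n}{n}z^n,\qquad s=s(z)=ze^{W(z)}.
\end{equation}
Since $s=z+O(z^2)$, every power series in $z$ can be rewritten as a power series in $s$. In particular there are unique numbers $c_n=c_n(p)$, with $c_0=1$, such that
\begin{equation}\label{e:C}
s=zC(s),\qquad C(v)=\sum_{n\ge0}c_nv^n.
\end{equation}
We write $\delta_x$ for the unit mass at $x$.

\begin{lemma}\label{l:positive}
We have $c_1=p(0)$, and $c_n\ge0$ for all $n$. For each $x$, the function $t\mapsto c_n(p+t\delta_x)$, $t\ge0$, is a polynomial with non-negative coefficients.
\end{lemma}

\begin{proof}
Order $\ZZ^d$ lexicographically. The sets $\{y>0\}$ and $\{y<0\}$ are closed under addition. For $\mu\in\ell^1(\ZZ^d)$, let $\mu^+$ and $\mu^-$ be its restrictions to these sets. We compute with power series whose coefficients lie in the convolution algebra $\ell^1(\ZZ^d)$. Define $A$ and $B$ by
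\[
\delta_0-A=\exp\Bigl(-\sum_{n\ge1}\frac{z^n}{n}(p^{*n})^+\Bigr),\qquad
\delta_0-B=\exp\Bigl(-\sum_{n\ge1}\frac{z^n}{n}(p^{*n})^-\Bigr).
\]
These series have no constant term, and their coefficients are supported on $\{y>0\}$ and $\{y<0\}$ respectively. From $\delta_0-zp=\exp(-\sum_n z^np^{*n}/n)$ we obtain the Wiener--Hopf factorisation
\[
\delta_0-zp=e^{-W}(\delta_0-A)*(\delta_0-B).
\]
Multiplying by $e^W=s/z=C(s)$ gives
\[
C(s)\,\delta_0-sp=\delta_0-A-B+A*B.
\]
Restrict this identity to $\{y>0\}$, to $\{y<0\}$ and to $\{0\}$:
\begin{equation}\label{e:recursion}
A=sp^++(A*B)^+,\qquad B=sp^-+(A*B)^-,\qquad C(s)=1+sp(0)+(A*B)(0).
\end{equation}
The variable $z$ no longer appears. Expand $A=\sum_{n\ge1}A_ns^n$ and $B=\sum_{n\ge1}B_ns^n$. Then $A_1=p^+$, $B_1=p^-$ and $c_1=p(0)$, while for $n\ge2$,
\[
A_n=\sum_{i=1}^{n-1}(A_i*B_{n-i})^+,\qquad
B_n=\sum_{i=1}^{n-1}(A_i*B_{n-i})^-,\qquad
c_n=\sum_{i=1}^{n-1}(A_i*B_{n-i})(0).
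\]
These formulas involve only sums, convolutions and restrictions. Both claims follow by induction.
\end{proof}

The hitting times appear when we differentiate with respect to the step distribution. For $x\ne0$, let $\gamma_n(x)$ be the derivative of $c_n(p+t\delta_x)$ at $t=0$. By Lemma \ref{l:positive}, $\gamma_n(x)\ge0$ and $\gamma_0(x)=\gamma_1(x)=0$.

\begin{lemma}\label{l:derivative}
We have $1-zC'(s)=1/G_0(z)$, and for $x\ne0$,
\[
\frac{G_{-x}(z)}{G_0(z)}=\sum_{n\ge1}\gamma_{n+1}(x)\,s^n.
\]
\end{lemma}

\begin{proof}
By \eqref{e:s}, $zs'/s=G_0$. Differentiating \eqref{e:C} in $z$ gives $s'(1-zC'(s))=s/z$, and the first claim follows.

Now replace $p$ by $p+t\delta_x$. The coefficients of $W$, $s$ and $C$ become polynomials in $t$, and we use a dot for the derivative at $t=0$. As $\dot u_n=n\,p^{*(n-1)}(-x)$, we have $\dot W=zG_{-x}$, and so $\dot s=szG_{-x}$. Differentiating \eqref{e:C} in $t$, with $z$ fixed, gives
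\[
\dot s\,(1-zC'(s))=z\sum_n\gamma_n(x)s^n.
\]
The left-hand side equals $szG_{-x}/G_0$. It remains to divide by $sz$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:lattice}]
The series $s(z)$ has non-negative coefficients and converges for $0\le z<1$. Since $c_n\ge0$, Tonelli's theorem shows that \eqref{e:C} holds numerically in this range. Let $s_*=s(1-)$. If $c_n>0$ for some $n\ge2$, the inequality $s\ge zc_ns^n$ shows that $s_*<\infty$. Otherwise $s=z/(1-c_1z)$ with $c_1<1$, and again $s_*<\infty$. Monotone convergence gives $C(s_*)=s_*$. Hence
\begin{equation}\label{e:Y}
\PP(Y_1=1-n)=c_ns_*^{\,n-1},\qquad n\ge0,
\end{equation}
defines a skip-free walk, for which $\chi(v)=C(s_*v)/s_*$. The series $s/s_*$ solves $w=z\chi(w)$, so $w=s/s_*$. In particular $w(1)=1$, so that $\EE Y_1\ge0$. By \eqref{e:lagrange}, the return probabilities of $Y$ have generating function $zs'/s=G_0$.

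The conditions $zw'/w=G_0$ and $w(1)=1$ determine $w$, and $w$ determines $\chi$. This proves uniqueness.

Finally, \eqref{e:green} and Lemma \ref{l:derivative} give
\[
\EE_x[z^{T_0}]=\sum_{n\ge1}\gamma_{n+1}(x)s_*^n\,w(z)^n,\qquad0\le z<1.
\]
Letting $z\uparrow1$, we see that the non-negative numbers $\gamma_{n+1}(x)s_*^n$ have sum $\PP_x(T_0<\infty)$. We take them as the probabilities $\PP(H_x=n)$, and put the remaining mass at infinity.
\end{proof}

The theorem leads to an explicit description of all possible sequences of return probabilities. We write $[v^n]$ for the coefficient of $v^n$.

\begin{corollary}\label{c:sequences}
Let $(u_n)_{n\ge1}$ be a sequence in $[0,1]$, and define $c_1,c_2,\dots$ recursively by
\[
u_n=[v^n]\,(1+c_1v+c_2v^2+\cdots)^n.
\]
There is a random walk on some $\ZZ^d$ with $\PP(S_n=0)=u_n$ for all $n$ if and only if every $c_n$ is non-negative. One may then take $d=1$.
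\end{corollary}

\begin{proof}
By Lagrange inversion, these $c_n$ are the numbers defined by \eqref{e:s} and \eqref{e:C}. Necessity is therefore Lemma \ref{l:positive}. For sufficiency, the case $u_n\equiv1$ is realised by the constant walk. In every other case, the construction \eqref{e:Y} applies without change.
\end{proof}

For example, simple random walk on $\ZZ^2$ has $c_2=2/4^2$, $c_4=3/4^4$ and $c_6=10/4^6$. It has exactly the same return probabilities as a one-dimensional walk with steps $1,-1,-3,-5,\dots$.

\begin{remark}
The factorisation used in Lemma \ref{l:positive} is that of Spitzer and Baxter, and $A$, $B$ are the transforms of the strict ladder variables. Reading it as a system of convolution equations is also classical; see \cite[Chapter XII]{Fel} and Vigon's \emph{\'equations amicales} \cite{Vig}. What matters here is the choice of $s$ as the variable.

The numbers $c_n$ have appeared outside probability. Lagrange inversion gives
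\[
c_n=-\frac1{n-1}\,[z^n]\,e^{-(n-1)W(z)},\qquad n\ge2,
\]
which expands as an alternating sum over partitions of $n$ steps into blocks of sum zero. Such sums count weighted plane trees \cite{Koc} and polynomials with prescribed multipliers \cite{Sug}, which gives another explanation of their sign. For certain $p$ on $\ZZ^2$, the series $C(s)/s$ also arises in mirror symmetry \cite{GRZ}. None of these results is used here.
\end{remark}

\begin{remark}
The proof needs only a translation-invariant total order, so it works on any countable torsion-free abelian group. Torsion cannot be allowed: the walk that alternates between the two points of $\ZZ/2\ZZ$ has $c_4=-1/8$.
\end{remark}

\section{The general case}\label{s:general}

From now on $X$ is a L\'evy process that hits points. The first subsection collects the facts we need about capacities and about processes with no positive jumps. The second constructs a random walk inside $X$, and the third states and proves the main theorem.

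\subsection{The capacity of a point}

For $q>0$, let $h_q(y)=\EE[e^{-qT_y}]$ when $y\ne0$, and $h_q(0)=1$. The $q$-capacity of a point is
\[
\Phi(q)=q\int_\RR h_q(y)\,\dd y.
\]
We use the following results of Kesten and Bretagnolle; see \cite[\S II.5]{Ber} and \cite[\S43]{Sato}.
\begin{enumerate}[(a)]
\item $\Phi(q)\in(0,\infty)$, and $u^q=h_q/\Phi(q)$ is a density of the measure $\int_0^\infty e^{-qt}\PP(X_t\in\cdot)\,\dd t$.
\item Either $X$ has unbounded variation, in which case $0$ is regular for itself and $h_q$ is continuous, or $X$ has bounded variation and a non-zero drift.
\end{enumerate}
The strong Markov property gives
\begin{equation}\label{e:super}
h_q(y+y')\ge h_q(y)h_q(y').
\end{equation}

\begin{lemma}\label{l:near}
After replacing $X$ by $-X$ if necessary, $h_q(y)\to1$ as $y\downarrow0$, for every $q>0$.
\end{lemma}

\begin{proof}
By (b), we need only treat bounded variation with drift $b>0$. The total size of the jumps up to time $2y/b$ is $o(y)$ almost surely as $y\downarrow0$. For small $y$, the process has therefore passed above $y$ by that time, and each point of $(0,y)$ has been either hit or jumped over. Hence $y^{-1}\int_0^yh_q\to1$. By \eqref{e:super},
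\[
h_q(y)\ge\frac1y\int_0^yh_q(r)h_q(y-r)\,\dd r\ge\frac2y\int_0^yh_q(r)\,\dd r-1\longrightarrow1.\qedhere
\]
\end{proof}

Reflection does not change $\Phi$, so we assume from now on that the conclusion of the lemma holds for $X$ itself.

Let $\mathcal S$ be the class of non-zero functions of the form
\begin{equation}\label{e:psi}
\psi(\theta)=b\theta+\int_{[0,\infty)}\frac{e^{-\theta y}-1+\theta y}{y^2}\,M(\dd y),\qquad\theta\ge0,
\end{equation}
where $b\ge0$, the measure $M$ integrates $1\wedge y^{-1}$, and the integrand is read as $\theta^2/2$ at $y=0$. These are exactly the Laplace exponents $\psi(\theta)=\log\EE e^{\theta Y_1}$ of non-zero L\'evy processes $Y$ with no positive jumps and non-negative mean. Each $\psi\in\mathcal S$ is an increasing bijection of $[0,\infty)$. If $\Lambda$ is its inverse and $\tau_y^+=\inf\{t:Y_t>y\}$, then
\begin{equation}\label{e:passage}
\EE[e^{-q\tau_y^+}]=e^{-y\Lambda(q)},
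\end{equation}
and the resolvent density of $Y$ at $y>0$ is $\Lambda'(q)e^{-y\Lambda(q)}$; see \cite[Theorem 3.12 and Corollary 8.9]{Kyp}. By (a), the capacity function of $Y$ is
\begin{equation}\label{e:capY}
1/\Lambda'=\psi'\circ\Lambda.
\end{equation}

\subsection{An embedded random walk}

We work under $\PP$. For $\eps>0$, put $V_0=0$ and
\[
V_{n+1}=\inf\bigl\{t>V_n:X_t\in\eps\ZZ\setminus\{X_{V_n}\}\bigr\},\qquad S_n=X_{V_n}/\eps,\qquad m=\EE V_1.
\]
These objects depend on $\eps$, which we leave out of the notation.

Fix $\eta>0$. By Lemma \ref{l:near}, if $\eps$ is small then $\PP(T_y\le\eta)\ge1/2$ for all $y\in(0,2\eps]$. Every interval $(x,x+2\eps]$ contains a point of $\eps\ZZ\setminus\{0\}$, so the Markov property gives
\[
\PP(V_1>t+\eta)\le\tfrac12\PP(V_1>t),\qquad t\ge0.
\]
Hence $\EE(V_1-t)^+\le2\eta\,\PP(V_1>t)$. Taking $t=0$, and then integrating over $t$, we find $m\le2\eta$ and $\EE V_1^2\le4\eta m$. Also $V_1>0$, by right-continuity of the paths.

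By the strong Markov property, $(S_n,V_n)$ is a random walk on $\ZZ\times[0,\infty)$. Since $\eta$ was arbitrary, Kolmogorov's inequality shows that, as $\eps\downarrow0$,
\begin{equation}\label{e:lln}
m\to0\qquad\text{and}\qquad\max_{n\le t/m}|V_n-nm|\to0\quad\text{in probability, for each }t>0.
\end{equation}
Let $N_k=\inf\{n\ge0:S_n=k\}$. For $k\ne0$ we have $T_{k\eps}=V_{N_k}$, where $V_\infty=\infty$. Define
\begin{equation}\label{e:Phieps}
\Phi_\eps(q)=q\eps\sum_{k\in\ZZ}\EE\bigl[(1+mq)^{-N_k}\bigr],\qquad q>0.
\end{equation}

\begin{lemma}\label{l:embed}
\begin{enumerate}[(i)]
\item Let $y\ne0$, and let $\eps\downarrow0$ through values for which $y\in\eps\ZZ$. Then $mN_{y/\eps}\to T_y$ in probability, as random variables in $[0,\infty]$.
\item For every $q>0$, $\Phi_\eps(q)\to\Phi(q)$ as $\eps\downarrow0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) If $T_y=\infty$, then $N_{y/\eps}=\infty$. Suppose that $T_y\le t$, that $m<1/2$, and that $|V_n-nm|\le\delta<1/2$ for all $n\le(t+2)/m$. Then $V_{\lfloor(t+2)/m\rfloor}>t$, so $N_{y/\eps}\le(t+2)/m$ and $|mN_{y/\eps}-T_y|\le\delta$. The claim follows from \eqref{e:lln}.

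(ii) Let $R(n)$ be the number of distinct points among $S_0,\dots,S_n$, and let $J(t)=\max\{n:V_n\le t\}$. We compare three non-decreasing functions:
\[
\rho(t)=\int_\RR\PP(T_y\le t)\,\dd y,\qquad\tilde\rho_\eps(t)=\eps\,\EE R(J(t)),\qquad\rho_\eps(t)=\eps\,\EE R(\lfloor t/m\rfloor).
\]

Put $\beta_\eps=\inf_{0\le y\le\eps}h_q(y)$, which tends to $1$. By \eqref{e:super}, for $k\eps\le y\le(k+1)\eps$,
\[
\beta_\eps h_q(k\eps)\le h_q(y)\le\beta_\eps^{-1}h_q((k+1)\eps).
\]
Therefore
\[
\int_0^\infty qe^{-qt}\tilde\rho_\eps(t)\,\dd t=\eps\sum_{k\in\ZZ}h_q(k\eps)\longrightarrow\int_\RR h_q(y)\,\dd y=\int_0^\infty qe^{-qt}\rho(t)\,\dd t.
\]
This holds for all $q>0$, so $\tilde\rho_\eps\to\rho$ at the continuity points of $\rho$.

Next fix $0<\delta<t$, and let $K=\lfloor t/m\rfloor$. The Markov property of $(S,V)$, applied at time $J(t+\delta)+1$ and at time $K$ respectively, gives
\begin{align*}
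\rho_\eps(t)&\le\tilde\rho_\eps(t+\delta)+\PP(V_K>t+\delta)\,\rho_\eps(t),\\
\tilde\rho_\eps(t-\delta)&\le\rho_\eps(t)+\PP(V_K\le t-\delta)\,\tilde\rho_\eps(t-\delta).
\end{align*}
Both probabilities tend to zero by \eqref{e:lln}. Thus $\rho_\eps\to\rho$ at the continuity points $t>0$ of $\rho$, and $\rho_\eps(1)$ stays bounded. Subadditivity of the range gives $\rho_\eps(t)\le(1+2t)\rho_\eps(1)$ when $m\le1/2$.

Finally, let $q_\eps=m^{-1}\log(1+mq)$, which tends to $q$. By dominated convergence,
\[
\frac{\Phi_\eps(q)}{q}=\int_0^\infty q_\eps e^{-q_\eps t}\rho_\eps(t)\,\dd t\longrightarrow\int_0^\infty qe^{-qt}\rho(t)\,\dd t=\frac{\Phi(q)}q.\qedhere
\]
\end{proof}

\subsection{The hitting time of zero}

We can now state the main result of the paper.

\begin{theorem}\label{t:main}
Let $X$ be a real L\'evy process that hits points, with capacity function $\Phi$.
\begin{enumerate}[(i)]
\item The function $\Lambda(q)=\int_0^q\dd r/\Phi(r)$ is an increasing bijection of $[0,\infty)$, and its inverse $\psi$ belongs to $\mathcal S$. The L\'evy process $Y$ with Laplace exponent $\psi$ has capacity function $\Phi$. It is the only one with this property, in law, among processes with no positive jumps and non-negative mean.
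\item For each $x\ne0$ there is a random variable $H_x$ in $[0,\infty]$, independent of $Y$, such that $T_0$ under $\PP_x$ has the law of $\tau^+_{H_x}$, where $\tau_\infty^+=\infty$. Its law is determined by
\[
\EE[e^{-\theta H_x}]=\EE_x[e^{-\psi(\theta)T_0}],\qquad\theta>0.
\]
\end{enumerate}
\end{theorem}

We call $Y$ the \emph{companion} of $X$. To construct it, apply Theorem \ref{t:lattice} to the embedded walk $S$. Let $Y^\eps$ be the resulting skip-free walk, with first passage generating function $w$, and set
\[
\psi_\eps(\theta)=\frac1m\Bigl(\EE\bigl[e^{\eps\theta Y_1^\eps}\bigr]-1\Bigr),\qquad\theta\ge0.
\]
Since $\EE Y^\eps_1\ge0$, this is a convex increasing bijection of $[0,\infty)$. Let $\Lambda_\eps$ be its inverse. The equation $w=z\chi(w)$ can be written $1/z=\EE[w^{-Y^\eps_1}]$, and so
\begin{equation}\label{e:wLambda}
w\Bigl(\frac1{1+mq}\Bigr)=e^{-\eps\Lambda_\eps(q)}.
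\end{equation}

\begin{lemma}\label{l:approx}
\begin{enumerate}[(i)]
\item $\Lambda_\eps'=1/\Phi_\eps$ on $(0,\infty)$.
\item The function $\kappa_\eps=\psi_\eps''-\eps^2\psi_\eps$ is completely monotone on $(0,\infty)$.
\item $\Phi_\eps(r)^2\ge(r\wedge1)\bigl(\Phi_\eps(1)^2-\eps^2\bigr)$ for all $r>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $z=1/(1+mq)$. Differentiating \eqref{e:wLambda} and using $zw'/w=G_0$ gives $\Lambda_\eps'(q)=mzG_0(z)/\eps$. On the other hand, $1-z=mqz$, so \eqref{e:Phieps} reads
\[
\Phi_\eps(q)=q\eps\sum_k\frac{G_k(z)}{G_0(z)}=\frac{q\eps}{(1-z)G_0(z)}=\frac{\eps}{mzG_0(z)}.
\]

(ii) The contributions of the steps $\pm1$ cancel, leaving
\[
\kappa_\eps(\theta)=\frac{\eps^2}{m}\Bigl(1-\PP(Y_1^\eps=0)+\sum_{j\ge2}(j^2-1)\,\PP(Y_1^\eps=-j)\,e^{-\eps j\theta}\Bigr).
\]

(iii) By (i), $\Phi_\eps=\psi_\eps'\circ\Lambda_\eps$. In particular $\Phi_\eps$ is non-decreasing, which settles the case $r\ge1$. Moreover,
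\[
\frac{\dd}{\dd q}\bigl(\Phi_\eps(q)^2-\eps^2q^2\bigr)=2\kappa_\eps(\Lambda_\eps(q)),
\]
which is non-increasing by (ii). So $\Phi_\eps(q)^2-\eps^2q^2$ is concave, with a non-negative limit at zero. This gives the claim for $r\le1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
(i) By Lemma \ref{l:embed}(ii) and Lemma \ref{l:approx}(iii), for small $\eps$ the functions $1/\Phi_\eps(r)$ are bounded by a fixed multiple of $(r\wedge1)^{-1/2}$. Dominated convergence shows that $\Lambda$ is finite and that $\Lambda_\eps\to\Lambda$ pointwise. Since $\Phi(q)/q=\int h_q$ is non-increasing, $\Phi(q)\le q\Phi(1)$ for $q\ge1$, and hence $\Lambda(\infty)=\infty$. Thus $\Lambda$ is an increasing bijection of $[0,\infty)$, and the inverses $\psi_\eps$ converge to $\psi$ locally uniformly.

It follows that $\kappa_\eps\to\psi''$ as distributions on $(0,\infty)$. By Lemma \ref{l:approx}(ii), $(-1)^k\psi^{(k+2)}$ is a non-negative distribution for every $k\ge0$. So $\psi''$ is a completely monotone function, and Bernstein's theorem gives a measure $M$ with
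\[
\psi''(\theta)=\int_{[0,\infty)}e^{-\theta y}M(\dd y).
\]
The function $\psi$ is convex and increasing, with $\psi(0)=0$, so $b=\psi'(0+)$ lies in $[0,\infty)$. Integrating twice yields \eqref{e:psi}, and the finiteness of $\psi(1)$ shows that $M$ integrates $1\wedge y^{-1}$. Hence $\psi\in\mathcal S$. The remaining claims in (i) follow from \eqref{e:capY}.

(ii) Let $\eps\downarrow0$ through values for which $k=-x/\eps$ is an integer. By Theorem \ref{t:lattice}, there are levels $H^\eps$ with $\EE[z^{N_k}]=\EE[w(z)^{H^\eps}]$. Fix $\theta>0$ and take $q=\psi_\eps(\theta)$ in \eqref{e:wLambda}. By Lemma \ref{l:embed}(i),
\[
\EE[e^{-\theta\eps H^\eps}]=\EE\bigl[(1+m\psi_\eps(\theta))^{-N_k}\bigr]\longrightarrow\EE[e^{-\psi(\theta)T_{-x}}]=\EE_x[e^{-\psi(\theta)T_0}].
\]
The laws on $[0,\infty]$ form a compact set, so the limit is the Laplace transform of some $H_x$. Take $H_x$ independent of $Y$. Then \eqref{e:passage} gives
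\[
\EE\bigl[e^{-q\tau^+_{H_x}}\bigr]=\EE\bigl[e^{-\Lambda(q)H_x}\bigr]=\EE_x[e^{-qT_0}],\qquad q>0.\qedhere
\]
\end{proof}

\begin{remark}
Theorem \ref{t:main} is an identity in law. The proof does not construct $Y$ or $H_x$ from the path of $X$, and it would be interesting to have such a construction.
\end{remark}

\section{Applications}\label{s:app}

\subsection{The zero set of a L\'evy process}

Suppose that $X$ hits points and has unbounded variation. Apart from compound Poisson processes, these are exactly the L\'evy processes for which $0$ is regular for itself. Let $L$ be the local time at zero, normalised as an occupation density. Its inverse is a subordinator, possibly killed, with Laplace exponent $1/u^q(0)=\Phi(q)$; see \cite[\S V.1]{Ber}. The closed range of this subordinator is the closure of the zero set of $X$.

\begin{corollary}\label{c:zero}
\begin{enumerate}[(i)]
\item A function is the Laplace exponent of the inverse local time of such a process if and only if it equals $\psi'\circ\psi^{-1}$ for some $\psi\in\mathcal S$ with $\psi'(\infty)=\infty$. The function $\psi$ is then unique.
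\item The closure of the zero set of $X$ under $\PP_x$ has the same law as that of the companion $Y$ started from $-H_x$. Here $H_0=0$, and the second set is empty if $H_x=\infty$.
\item $\Phi^2$ is a Bernstein function. For each $t>0$, the variable $L_t$ under $\PP$ is distributed as the modulus of a scale mixture of centred Gaussian variables. In particular it has a non-increasing density.
\end{enumerate}
\end{corollary}

\begin{proof}
We have $u^q(0)=\EE\int_0^\infty e^{-qt}\,\dd L_t\to0$ as $q\to\infty$. So the exponent of the companion satisfies $\psi'(\infty)=\Phi(\infty)=\infty$, which means that $Y$ has unbounded variation. Part (i) now follows from Theorem \ref{t:main}(i) and \eqref{e:capY}. Part (ii) follows from Theorem \ref{t:main}(ii) and the strong Markov property at the first zero.

For (iii), note that $(\Phi^2)'=2\psi''\circ\Lambda$. This is completely monotone, because $\psi''$ is completely monotone and $\Lambda$ is a Bernstein function. Let $\zeta$ be a subordinator with exponent $\Phi^2$, and let $\mathcal N$ be an independent standard Gaussian variable. The variable $\ell^2/(2\mathcal N^2)$ has Laplace transform $e^{-\ell\sqrt q}$. So the inverse local time at $\ell$ has the law of $\zeta(\ell^2/(2\mathcal N^2))$. With $I_t=\inf\{r:\zeta(r)\ge t\}$, which is positive and finite, we obtain
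\[
\PP(L_t>\ell)=\PP\bigl(\zeta(\ell^2/(2\mathcal N^2))<t\bigr)=\PP\bigl(\sqrt{2I_t}\,|\mathcal N|>\ell\bigr).\qedhere
\]
\end{proof}

Part (i) gives a test that can be applied to a candidate $\Phi$: invert $\int_0^q\dd r/\Phi(r)$, and check that the second derivative of the inverse is completely monotone. Among the powers $q^\beta$ with $\beta>0$, it admits exactly those with $\beta\le1/2$.

The test is strictly stronger than the Bernstein property in (iii). For $\Phi(q)=\sqrt{\log(1+q)}$ we find $\psi''=1/(2+2\psi)$. This function is not constant and has derivative zero at the origin, so it is not completely monotone.

\subsection{The stable process}

Let $X$ be strictly stable, with index $\alpha\in(1,2)$ and positivity parameter $\rho=1-\hat\rho$. We normalise it as in \cite{KKPW}, so that $\Psi(\theta)=|\theta|^\alpha e^{-\iu\pi\alpha(\rho-1/2)\operatorname{sgn}\theta}$. Fourier inversion gives
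\[
u^q(0)=\frac{b}{\alpha}\,q^{1/\alpha-1},\qquad b=\frac{\sin(\pi\rho)}{\sin(\pi/\alpha)}.
\]
Hence $\Lambda(q)=bq^{1/\alpha}$, and the companion is a spectrally negative $\alpha$-stable process. Theorem \ref{t:main} says that $T_0$ has the law of $(bH_x)^\alpha Z$, where $Z$ is independent of $H_x$ and $\EE e^{-qZ}=e^{-q^{1/\alpha}}$.

The main theorem of \cite{KKPW} states that, for $-1/\alpha<\operatorname{Re}s<2-1/\alpha$,
\[
\EE_1[T_0^{s-1}]=\frac{\sin(\pi/\alpha)}{\sin(\pi\hat\rho)}\,
\frac{\sin\bigl(\pi\hat\rho(1-\alpha+\alpha s)\bigr)}{\sin\bigl(\frac\pi\alpha(1-\alpha+\alpha s)\bigr)}
\times\frac{\Gamma(1+\alpha-\alpha s)}{\Gamma(2-s)}.
\]
The ratio of gamma functions is $\EE[Z^{s-1}]$, and so the trigonometric factor is the Mellin transform of $(bH_1)^\alpha$. This is the factorisation of \cite{LS}. The companion explains why the gamma factor does not depend on $\rho$.

\subsection{The first return time of a random walk}

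Let $S$ be a random walk on $\ZZ^d$, and put $f_n=\PP_0(T_0=n)$.

\begin{corollary}\label{c:inequality}
For every $n\ge3$,
\begin{equation}\label{e:ff}
\sum_{k=1}^{n-1}f_kf_{n-k}\le2f_n.
\end{equation}
If $p(0)=0$, then $T_0$ under $\PP_0$ is stochastically at least as large as it is for simple random walk on $\ZZ$. That is,
\[
\PP_0(T_0>n)\ge\binom{2k}{k}4^{-k},\qquad k=\lfloor n/2\rfloor.
\]
\end{corollary}

\begin{proof}
Let $F(z)=\sum_nf_nz^n$. By \eqref{e:green} and Lemma \ref{l:derivative}, $F=zC'(s)$ and $zs'=s/(1-F)$. Differentiating the first of these, we get
\[
(1-F)\,zF'=F-F^2+zs\,C''(s).
\]
For $D=2F-F^2=\sum_nD_nz^n$, this becomes
\[
zD'-2D=2z\bigl(sC''(s)-C'(s)\bigr)=2z\sum_{j\ge1}j(j-2)\,c_js^{j-1}.
\]
The term $j=1$ contributes only to the coefficient of $z$. Every other term has non-negative coefficients in $z$, by Lemma \ref{l:positive}. So $(n-2)D_n\ge0$ for $n\ge2$, which proves \eqref{e:ff}.

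If $p(0)=0$, then $D_1=0$ and $D_2=2f_2\ge0$, while $D(1)\le1$. Thus $D$ is the generating function of a law on $\{2,3,\dots,\infty\}$, and $F=1-\sqrt{1-D}$. The function $1-\sqrt{1-v}$ generates a variable $N$ with $\PP(N>k)=\binom{2k}k4^{-k}$. Hence $T_0$ is distributed as a sum of $N$ independent terms, each at least $2$.
\end{proof}

Simple random walk on $\ZZ$ has $D(z)=z^2$, so it gives equality in both statements.

\subsection{Local ratio limit theorems}

Let $S$ be an irreducible recurrent walk on $\ZZ^d$, and suppose that $u_n>0$ for all large $n$. Its potential kernel is
\[
a(x)=\sum_{n\ge0}\bigl(u_n-\PP_x(S_n=0)\bigr).
\]
We shall use two known results.

First, if $d=1$ and the steps have finite variance $\sigma^2$, then for each $x$,
\begin{equation}\label{e:finitevar}
n^{3/2}\,\PP_x(T_0=n)\longrightarrow\frac{\sigma}{\sqrt{2\pi}}\bigl(a(x)+\Ind_{\{x=0\}}\bigr);
\end{equation}
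see \cite{Kes63,Uch}. Second, in every other case, $a$ is the only function $g\ge0$ satisfying
\begin{equation}\label{e:poisson}
g(0)=0,\qquad\sum_yp(y)g(x+y)-g(x)=\Ind_{\{x=0\}}\quad\text{for all }x;
\end{equation}
see \cite[\S31]{Spi}.

\begin{theorem}\label{t:ratio}
With no further assumption on the step distribution, as $n\to\infty$,
\[
\frac{f_{n+1}}{f_n}\to1,\qquad\frac1{f_n}\sum_{k=1}^{n-1}f_kf_{n-k}\to2,\qquad\frac{\PP_x(T_0=n)}{f_n}\to a(x)\quad(x\ne0).
\]
\end{theorem}

Write $e_n(x)=\PP_x(T_0=n)$. The next lemma uses a binomial comparison in the manner of Chung and Erd\H{o}s \cite{CE}. Theorem \ref{t:lattice} lets us apply it to hitting times, uniformly in the starting point.

\begin{lemma}\label{l:shift}
For every $k\ge1$ and $\eta>0$ there are $K,\delta>0$ such that
\[
|e_{n+k}(x)-e_n(x)|\le\eta\,e_n(x)+Ke^{-\delta n},\qquad n\ge1,\ x\in\ZZ^d.
\]
\end{lemma}

\begin{proof}
Suppose first that $\beta=u_k=\PP(Y_k=0)$ is positive, and write the law of $Y_k$ as $\beta\delta_0+(1-\beta)\nu$. For $n=kN+r$ with $0\le r<k$,
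\[
\PP(Y_n=h)=\sum_j\mathrm{b}(N,j)\,\pi_j(h),\qquad \mathrm{b}(N,j)=\binom Nj(1-\beta)^j\beta^{N-j},
\]
where $\pi_j$ is the convolution of $\nu^{*j}$ with the law of $Y_r$. Replacing $n$ by $n+k$ changes $N$ to $N+1$, and
\[
\frac{\mathrm{b}(N+1,j)}{\mathrm{b}(N,j)}=\frac{\beta(N+1)}{N+1-j}.
\]
For large $N$, this ratio is within $\eta/2$ of $1$ when $j/N$ lies in a small enough neighbourhood of $1-\beta$. The other values of $j$ have exponentially small total mass under both binomial laws. So, uniformly in $h$,
\[
|\PP(Y_{n+k}=h)-\PP(Y_n=h)|\le\tfrac\eta2\,\PP(Y_n=h)+Ke^{-\delta n}.
\]
Use $\PP(\tau_h=n)=\frac hn\PP(Y_n=h)$, noting that only $h\le n+k$ matters. After enlarging $K$, we obtain the required inequality with $\PP(\tau_h=n)$ in place of $e_n(x)$, uniformly in $h$.

Averaging over $H_x$ gives the inequality for $x\ne0$. The case $x=0$ follows from $f_{n+1}=\sum_{y\ne0}p(y)e_n(y)$. We have now treated all large $k$. Comparing two consecutive such values gives the case $k=1$, and iteration gives every $k$.
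\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ratio}]
By \eqref{e:ff}, $f_{n+k}\ge\frac12f_nf_k$ whenever $n+k\ge3$. The set $\{k:f_k>0\}$ has greatest common divisor $1$ and contains some $k\ge2$, so $f_n>0$ for all large $n$. Fekete's lemma, applied to $f_n/2$, shows that $f_n^{1/n}$ converges. The limit is $1$, because the walk is null recurrent and so $\sum_nnf_n=\infty$. Thus the error terms in Lemma \ref{l:shift} are $o(f_n)$, and the first limit follows.

For each $j$, the first limit gives
\[
\liminf_{n\to\infty}\frac1{f_n}\sum_{k=1}^{n-1}f_kf_{n-k}\ge2\sum_{k=1}^jf_k.
\]
The right-hand side tends to $2$ as $j\to\infty$, by recurrence. Together with \eqref{e:ff}, this proves the second limit.

For the third, \eqref{e:finitevar} allows us to exclude one-dimensional walks of finite variance. Given $x\ne0$, irreducibility provides $k$ with $\PP_0(S_k=x,\,T_0>k)>0$. Since
\[
f_{n+k}\ge\PP_0(S_k=x,\,T_0>k)\,e_n(x),
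\]
the ratio $e_n(x)/f_n$ is bounded for large $n$. Take any subsequence along which it converges for every $x\ne0$. Call the limit $g(x)$, and put $g(0)=0$. It is enough to prove \eqref{e:poisson}. All limits in $n$ below are taken along this subsequence.

We have $e_{n+1}(x)=\sum_{y\ne-x}p(y)e_n(x+y)$, and Lemma \ref{l:shift} shows that $e_{n+1}(x)/f_n\to g(x)+\Ind_{\{x=0\}}$. Therefore
\begin{equation}\label{e:Delta}
\Delta(x):=g(x)+\Ind_{\{x=0\}}-\sum_yp(y)g(x+y)=\lim_{r\to\infty}\lim_n\sum_{|y|>r}p(y)\frac{e_n(x+y)}{f_n}\ge0.
\end{equation}
We must show that $\Delta=0$, and we begin by showing that it is constant. For $x\ne0$, $|y|>|x|$ and $n>j$,
\[
e_n(x+y)\ge\sum_{k=1}^j\PP_{x+y}(T_y=k<T_0)\,e_{n-k}(y).
\]
As $|y|\to\infty$,
\[
\PP_{x+y}(T_y=k<T_0)=\PP_x(T_0=k<T_{-y})\longrightarrow\PP_x(T_0=k).
\]
Substitute this into \eqref{e:Delta}, and use Lemma \ref{l:shift}, which is uniform in $y$, to replace $e_{n-k}(y)$ by $e_n(y)$. The result is $\Delta(x)\ge\PP_x(T_0\le j)\,\Delta(0)$. Letting $j\to\infty$, recurrence gives $\Delta(x)\ge\Delta(0)$. Exchanging the roles of $y$ and $x+y$ gives the reverse inequality. So $\Delta$ is a constant.

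Iterating \eqref{e:Delta} along the walk until it hits zero, we obtain $g(x)\ge\Delta\,\EE_xT_0$ for $x\ne0$. Then \eqref{e:Delta} at $x=0$ gives
\[
1\ge\sum_{y\ne0}p(y)g(y)\ge\Delta\,(\EE_0T_0-1).
\]
Since $\EE_0T_0=\infty$, this forces $\Delta=0$. Hence $g$ satisfies \eqref{e:poisson}, and $g=a$.
\end{proof}

\end{document}
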